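\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,parskip}
\usepackage[hidelinks]{hyperref}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\Dol}{\mathrm{Dol}}
\newcommand{\Hod}{\mathrm{Hod}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Gl}{\operatorname{GL}}
\newcommand{\Sl}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\db}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\uO}{\underline{\Omega}}
\newcommand{\pb}{\preccurlyeq}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
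\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\title{The Riemann--Hilbert correspondence and the Hodge filtration of character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Hodge filtration of a character variety is computed by the algebraic differential forms on the corresponding moduli space of flat connections, without any compactification. The algebraic Hodge cohomology of the de Rham moduli space is finite dimensional, its Hodge--de Rham spectral sequence degenerates, and the Riemann--Hilbert correspondence carries the resulting filtration to Deligne's Hodge filtration on the Betti side. This holds for every smooth projective variety and every reductive group, in singular cohomology, in intersection cohomology, and on functorial resolutions, symplectic or not. It also holds for every subvariety which is algebraic on both sides. The proof combines two growth estimates for the Riemann--Hilbert correspondence with a comparison theorem for complex spaces carrying two algebraic structures.
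\end{abstract}

\tableofcontents

\section{Introduction}

Fix a connected smooth complex projective variety $X$ and a complex reductive group $G$. The \textbf{Betti} moduli space, or character variety, is the affine variety
\[M_\B(X,G)=\operatorname{Hom}(\pi_1(X),G)/\!/G.\]
The \textbf{de Rham} moduli space $M_\DR(X,G)$ is the quasi-projective coarse moduli space of $G$-bundles on $X$ with an integrable connection. We give both spaces their reduced structure. Taking monodromy defines the \textbf{Riemann--Hilbert correspondence}
\[M_\DR(X,G)^{\mathrm{an}}\simeq M_\B(X,G)^{\mathrm{an}},\]
which is biholomorphic but transcendental \cite{Si94}. We write $M(X,G)$ for this complex space together with its two algebraic structures. It is homeomorphic to the \textbf{Dolbeault} moduli space $M_\Dol(X,G)$ of Higgs bundles.

The P=W conjecture of de Cataldo, Hausel and Migliorini \cite{dCHM} describes the weight filtration of a character variety of a curve in Dolbeault terms, as the perverse filtration of the Hitchin map. It is a theorem for twisted $\Gl_n$-character varieties \cite{MS,HMMS}, and Su has extended it to generic character varieties of punctured curves for all connected reductive groups \cite{Su}. For the singular spaces $M(X,G)$, Felisetti and Mauri \cite{FM} considered three versions of the conjecture: in singular cohomology, in intersection cohomology (the PI=WI conjecture of de Cataldo and Maulik), and for a resolution. They proved all three for $\Gl_n$ and $\Sl_n$ when a symplectic resolution exists. The PI=WI conjecture for connected groups is the subject of a recent preprint of Fu, cited in \cite{HS}. The version for resolutions fails if the resolution is not assumed to be symplectic \cite[\S 5.6]{Ma}.

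This picture leaves out the de Rham space, and it leaves out the Hodge filtration of the character variety. We prove that the first computes the second. The statement holds in all three settings of \cite{FM}, with no hypothesis on $X$ or $G$.

For a smooth variety $U$, algebraic de Rham cohomology comes with the spectral sequence
\begin{equation}\label{eq:HdR}
E_1^{p,q}=H^q(U,\Omega^p_U)\Longrightarrow H^{p+q}(U,\CC),
\end{equation}
where coherent cohomology is taken in the Zariski topology. We call the $E_1$-page the \textbf{Hodge cohomology} of $U$, and the filtration on the abutment the \textbf{naive Hodge filtration}. If $U$ is singular, one replaces $\Omega^p$ with the Du Bois complex $\uO^p$, or with its analogue $I\Omega^p$ for intersection cohomology; see Section \ref{sec:hodgecoh}. For non-proper $U$ these objects usually carry little information. On a smooth affine variety of positive dimension, for instance, the Hodge cohomology is infinite dimensional and the naive filtration only records the degree. This is why Deligne's Hodge filtration $F$ is defined by logarithmic forms on a compactification.

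A morphism or a closed subscheme is called \textbf{bialgebraic} if it is algebraic for both the de Rham and the Betti structure.

\begin{mainthm}
Let $Y$ be $M(X,G)$, or any space obtained from it by a finite sequence of finite bialgebraic morphisms and blow-ups of bialgebraic subschemes. The Riemann--Hilbert correspondence induces the following isomorphisms for all $p$ and $q$:
\begin{enumerate}
\item $H^q(Y_\DR,\uO^p)\simeq \Gr_F^pH^{p+q}(Y_\B,\CC)$;
\item $H^q(Y_\DR,I\Omega^p)\simeq \Gr_F^pIH^{p+q}(Y_\B,\CC)$;
\item $H^q(Y_\DR,\Omega^p)\simeq H^q(\overline{Y}_\B,\Omega^p(\log D))$, if $Y$ is smooth and $\overline Y_\B$ is a smooth compactification of $Y_\B$ with simple normal crossing boundary $D$.
\end{enumerate}
In each case the Hodge--de Rham spectral sequence of $Y_\DR$ degenerates at $E_1$, and the naive Hodge filtration of $Y_\DR$ equals the Hodge filtration of the mixed Hodge structure of $Y_\B$.
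\end{mainthm}

Among the spaces $Y$ allowed here are all closed bialgebraic subvarieties of $M(X,G)$, their functorial resolutions, the twisted moduli spaces of a curve, and the symplectic resolutions of \cite{FM}.

\begin{proof}[Proof of Main theorem]
In Definition \ref{def:exp} we single out a class of complex spaces with two algebraic structures, which we call exponential. The space $M(X,G)$ is exponential by Theorem \ref{thm:Mexp}, and hence so is $Y$ by Proposition \ref{prop:stable}. Theorems \ref{thm:smooth}, \ref{thm:singular} and \ref{thm:IH} prove the three statements for every exponential space.
\end{proof}

Thus $M_\DR(X,G)$ has finite Hodge numbers, as a projective variety does, and they are the Hodge numbers of the character variety. In Section \ref{sec:appl} we deduce a vanishing theorem, a description of all regular differential forms on the de Rham side, a short proof of curious hard Lefschetz, and the invariance of the Hodge numbers of $M_\B(X,G)$ under Galois conjugation of $X$.

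The theorem concerns the Hodge filtration only. It neither uses nor reproves any P=W statement. When P=W is known and the mixed Hodge structure is of Hodge--Tate type, the two results together identify the perverse numbers of the Hitchin map with the Hodge numbers of the de Rham space. Table \ref{table} gives an example.

\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|ccccccccc}
$(p,q)$&$(0,0)$&$(2,0)$&$(4,0)$&$(6,0)$&$(1,1)$&$(3,1)$&$(5,1)$&$(2,2),\,(4,2)$&$(3,3)$\\ \hline
$H^q(M_\DR,\uO^p)$&1&1&1&1&0&0&0&$0,\ 16$&0\\
$H^q(M_\DR,I\Omega^p)$&1&1&1&1&0&0&0&$16,\ 16$&0\\
$H^q(\widetilde M_\DR,\Omega^p)$&1&1&1&1&1&6&1&$16,\ 16$&16
\end{tabular}
\caption{Hodge numbers of the moduli space of flat $\Sl_2$-connections on a curve of genus $2$, and of its symplectic resolution. All other Hodge numbers vanish; see Example \ref{ex:genus2}.}\label{table}
\end{table}

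\textbf{Earlier work.} For $G=\Gm$, a component of the de Rham space is the universal vector extension of an abelian variety. The theorem for this component amounts to the computation of the cohomology of its structure sheaf by Laumon and Coleman \cite{La,Co}. Arinkin and Lysenko computed the cohomology of the structure sheaf for $\Sl_2$-connections on $\PP^1$ with four poles \cite{AL}. The absence of non-constant regular functions is known in further cases; see for instance \cite{Bi}. On the Dolbeault side, a relation between differential forms and the perverse filtration is given by the symmetry conjectured by Shen and Yin and proved by Schnell \cite{SY,Sch}. The growth of monodromy at infinity in $M_\DR$ was studied by Simpson \cite{Si04}, and bialgebraic subvarieties appear in the theory of absolute sets \cite{BW,BBT}. We know of no earlier comparison of Hodge filtrations across the Riemann--Hilbert correspondence for a non-abelian group.

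\textbf{Polynomial vs logarithmic growth.} Algebraic coherent cohomology is computed by smooth forms of polynomial growth, a point of view which goes back to Cornalba and Griffiths \cite{CG}. Deligne's filtration is computed by forms of logarithmic growth. Since monodromy is exponential in the size of a connection, one may hope that the two conditions agree. We prove that they do for the values of functions. For differential forms, however, we only obtain exponential pointwise bounds.

We therefore estimate forms on average. The Chern--Levine--Nirenberg inequality bounds the volume of a K\"ahler form in terms of its potential. We construct a potential of polynomial size from Quillen's metric, and we prove a Dolbeault lemma for forms controlled by such potentials. These estimates are preserved by pull-back, so they pass to resolutions and hypercoverings. No description of the singularities of $M(X,G)$ is needed.

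\subsection{Outline of the paper}
\begin{itemize}
\item Section \ref{sec:prelim} fixes notation and states the known Dolbeault lemmas that we use.
\item In Section \ref{sec:exp} we define exponential spaces, and show that they admit resolutions and hypercoverings by exponential spaces.
\item In Section \ref{sec:dolb} we prove the new Dolbeault lemma.
\item In Section \ref{sec:comparison} we compare the two Hodge filtrations of an exponential space.
\item In Section \ref{sec:RH} we show that $M(X,G)$ is exponential.
\item Section \ref{sec:appl} contains the applications.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

Varieties are reduced and quasi-projective over $\CC$, and may be reducible. A \textbf{good compactification} of a smooth variety is a smooth projective one whose boundary is a simple normal crossing divisor. The letter $C$ denotes a positive constant which may change from line to line.

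\subsection{Growth of functions and metrics}
For real functions $a$ and $b\geq1$, we write $a\pb b$ if $a\leq Cb^C$ for some $C$. A \textbf{size function} on a variety $U$ is a continuous proper semialgebraic function $|\cdot|_U\colon U\to[3,\infty)$. A semialgebraic function of one variable has polynomial growth. Hence
\begin{equation}\label{eq:loj}
a\pb|\cdot|_U\quad\text{for every locally bounded semialgebraic function $a$ on $U$.}
\end{equation}
In particular, any two size functions are polynomially comparable.

A metric on a line bundle is described by its \textbf{weight} $\varphi=-\log|v|^2$, where $v$ is a local holomorphic frame. Weights add under tensor product. We call a weight on an algebraic line bundle \textbf{standard} if the metric is continuous and semialgebraic. By \eqref{eq:loj}, two standard weights differ by $O(\log|\cdot|_U)$. A function or a weight is \textbf{psh} if it is upper semicontinuous and subharmonic on every holomorphic disc. An ample line bundle has a standard psh weight, induced by a Fubini--Study metric.

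We will also use the following consequence of Kempf--Ness theory \cite{Ne}.

\begin{lem}\label{lem:lift}
If $R\to R/\!/G$ is a good quotient by a reductive group, then every compact subset of $R/\!/G$ is the image of a compact subset of $R$.
\end{lem}

\subsection{Hodge cohomology of singular varieties}\label{sec:hodgecoh}
Let $\epsilon\colon U_\bullet\to U$ be a proper hypercovering with smooth terms. The \textbf{Du Bois complex} $R\epsilon_*\Omega^\bullet_{U_\bullet}$, filtered by the degree of forms, does not depend on $\epsilon$ \cite{DB}. Its graded pieces are shifts of the complexes $\uO^p=R\epsilon_*\Omega^p_{U_\bullet}$. This gives the analogue of \eqref{eq:HdR}, with abutment $H^*(U,\CC)$.

If $U$ is irreducible of dimension $N$, let $IC_U$ be its intersection Hodge module \cite{Sa}, and set
\[I\Omega^p=\Gr^F_{-p}\operatorname{DR}(IC_U)[p-N].\]
The filtered algebraic de Rham complex of $IC_U$ gives the analogue of \eqref{eq:HdR} with abutment $IH^*(U,\CC)$. For reducible $U$ we take the direct sum over the irreducible components. If $U$ is smooth, then $\uO^p=I\Omega^p=\Omega^p$.

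\subsection{Dolbeault complexes with growth conditions}\label{sec:known}
Let $\overline U$ be a good compactification of a smooth variety $U$. Denote by $\cA^{p,q}(U)$ the space of smooth $(p,q)$-forms on $U$ all of whose derivatives, in the charts of $\overline U$, are $\pb|\cdot|_U$ in absolute value. These \textbf{tempered forms} are preserved by algebraic pull-back. Denote by $\cD^{p,q}(U)$ the space of currents on $U$ which extend to $\overline U$.

\begin{thm}[{\cite{Ka}, \cite[\S\S5 and 10]{KS}}]\label{thm:KS}
The sheaves on $\overline U$ defined by $(\cA^{p,\bullet},\db)$ and $(\cD^{p,\bullet},\db)$ are fine resolutions of the sheaf of $p$-forms which are holomorphic on $U$ and meromorphic on $\overline U$. In particular, $\cA^{p,\bullet}(U)\subset\cD^{p,\bullet}(U)$ is a quasi-isomorphism, and by GAGA both complexes compute $H^*(U,\Omega^p_U)$.
\end{thm}

Now let $D$ be a simple normal crossing divisor in a complex manifold $\overline V$ of dimension $N$, and let $V=\overline V\setminus D$. In a chart with $|z_j|<1$ and $D=\{z_1\cdots z_a=0\}$, we set
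\[
\zeta_j=\begin{cases}\log z_j&j\leq a,\\ z_j&j>a,\end{cases}\qquad
\omega_0=i\sum_jd\zeta_j\wedge d\bar\zeta_j,\qquad \ell=1-\sum_{j\leq a}\log|z_j|.
\]
A \textbf{box} is a polydisc of fixed small radius in the coordinates $\zeta$. The function $\ell$ is pluriharmonic, and its oscillation on boxes is bounded. If $\overline V$ is a good compactification, then $\ell$ is locally comparable to $\log|\cdot|_V$.

Let $\cE^{p,q}$ be the sheaf on $\overline V$ of \textbf{log forms}. These are the smooth forms on $V$ whose coefficients in the frame $d\zeta,d\bar\zeta$, and each of their derivatives in $\zeta,\bar\zeta$, are locally $\pb\ell$ in absolute value. Log forms are preserved by pull-back along \textbf{maps of pairs}, that is, holomorphic maps $f\colon\overline V{}'\to\overline V$ with $f^{-1}(D)\subset D'$.

\begin{thm}[{\cite[``Log forms'']{BKK}}]\label{thm:BKK}
The complex $(\cE^{p,\bullet},\db)$ is a fine resolution of $\Omega^p_{\overline V}(\log D)$.
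\end{thm}

\section{Exponential spaces and their resolutions}\label{sec:exp}

A \textbf{bialgebraic space} is a reduced complex space $Y$ identified with the analytification of two varieties $Y_\DR$ and $Y_\B$. We write
\[r=|\cdot|_{Y_\DR},\qquad \ell=\log|\cdot|_{Y_\B}.\]
A function $w$ on $Y$ is \textbf{moderate} if $|w|\pb\ell$. If $L$ and $L'$ are algebraic line bundles on $Y_\DR$ and $Y_\B$, then $L\otimes L'$ is a holomorphic line bundle on $Y$. A weight on it is \textbf{moderate} if it differs from the sum of two standard weights by a moderate function.

\begin{defn}[Exponential space]\label{def:exp}
A bialgebraic space $Y$ is \textbf{exponential} if the following conditions hold.
\begin{itemize}
\item[(E1)] We have $r\pb\ell$ and $\ell\pb r$.
\item[(E2)] For every line bundle on one of the varieties $Y_\DR$ and $Y_\B$, there is a line bundle on the other such that their tensor product has a moderate psh weight.
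\end{itemize}
\end{defn}

Assume (E1). On either side, the line bundles satisfying (E2) are closed under tensor product and include the ample ones. It is therefore enough to check (E2) for the inverse of a single ample line bundle on each side.

\begin{prop}\label{prop:stable}
Finite products and finite disjoint unions of exponential spaces are exponential. If $Y$ is exponential, and $\pi\colon Y'\to Y$ is a finite bialgebraic morphism or the blow-up of a bialgebraic subscheme, then $Y'$ is exponential.
\end{prop}

\begin{proof}
Proper morphisms pull size functions back to size functions, and finite morphisms pull ample bundles back to ample bundles. On a product we use the product of size functions and the exterior product of ample bundles. The only remaining point is (E2) for a blow-up.

Let $I$ be the ideal that we blow up, and let $E$ be the exceptional divisor. Let $\lambda_\DR$ and $\lambda_\B$ be the logarithms of the squared norm of the canonical section of $\cO(E)$, for standard metrics in the two algebraic structures. The difference $w=\lambda_\DR-\lambda_\B$ extends continuously across $E$. We claim that $w$ is moderate.

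Choose an ample bundle $A$ on $Y_\DR$ such that $\pi^*A(-E)$ is ample and $A\otimes I$ is generated by global sections $g_j$. If $\varphi$ is a standard weight on $A$, we may take $\lambda_\DR=\log\sum|g_j|^2-\varphi$. By (E2) there are a line bundle $L'$ on $Y_\B$, a standard weight $\varphi'$ on it, and a moderate function $v$ such that $-\varphi+\varphi'+v$ is psh.

Pull everything back to a resolution $V$ of $Y'_\B$, with a good compactification $\overline V$ in which the boundary and the closure of $E$ together have normal crossings. Extend $L'$ and $\cO(E)$ to $\overline V$, and trivialise them near a point of $\overline V$. The canonical section of $\cO(E)$ becomes a function $s$, which is a unit times a Laurent monomial in suitable coordinates. We have $\varphi'=O(\ell)$ and $\lambda_\B=\log|s|^2+O(\ell)$. The function
\[u=\log\sum|g_j/s|^2+(-\varphi+\varphi'+v)=\lambda_\DR-\log|s|^2+\varphi'+v\]
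is psh, and $u-w$ is moderate. By \eqref{eq:loj}, $\lambda_\DR\leq C\log r$, so that
\[u\leq C\ell^C-\log|s|^2.\]
The mean of $\log|s|^2$ over a box is $O(\ell)$. The sub-mean value inequality on boxes gives $u\pb\ell$, and hence $w\pb\ell$.

We can repeat this argument with the two structures exchanged. Indeed, by (E1) a function is moderate exactly when its absolute value is $\pb r$, and the values of $r$ on a box of a de Rham compactification are polynomially comparable. This gives $-w\pb\ell$ and proves the claim.

Now tensor the inverse of the de Rham bundle $\pi^*A(-E)$ with the Betti bundle $\pi^*L'(-E)$. The result is $\pi^*(A^{-1}\otimes L')$. By the claim, the pull-back of $-\varphi+\varphi'+v$ is a moderate psh weight on this tensor product. The other half of (E2) is symmetric.
\end{proof}

\begin{cor}\label{cor:hyper}
Let $Y$ be an exponential space. Then its functorial resolution is exponential. Moreover, there is a proper hypercovering $Y_\bullet\to Y$ whose terms are smooth and exponential and whose structure maps are bialgebraic. For each of the two algebraic structures, $Y_\bullet$ has a simplicial good compactification.
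\end{cor}

\begin{proof}
The functorial resolution of \cite{Te} is a sequence of blow-ups which commutes with regular morphisms, up to empty blow-ups. We argue as in \cite[Lemma 3.5]{FM}. For a finite set $S\subset Y$, the scheme $\coprod_{y\in S}\operatorname{Spec}\widehat\cO_{Y,y}$ has regular morphisms to both $Y_\DR$ and $Y_\B$. Choose $S$ to contain any given point and to meet the images of all the centres of both sequences. It follows that the two sequences have the same analytic centres. Proposition \ref{prop:stable} now gives the first statement.

For the second statement we use the split construction of \cite[\S6.2]{De3}. Given the $n$-skeleton, the non-degenerate part of $Y_{n+1}$ is the functorial resolution of the reduction of $(\operatorname{cosk}_nY_\bullet)_{n+1}$. This reduction is a closed bialgebraic subvariety of a power of $Y_n$, so $Y_{n+1}$ is exponential. In either structure, we compactify the non-degenerate part so that its map to the coskeleton of the compactified $n$-skeleton extends.
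\end{proof}

\section{A Dolbeault lemma}\label{sec:dolb}

In this section $(\overline V,D)$, $\omega_0$ and $\ell$ are as in Section \ref{sec:known}. Every estimate is local on $\overline V$: it is required on the intersection of $V$ with some neighbourhood of each point of $\overline V$.

\subsection{Slow metrics}

\begin{defn}
A continuous semipositive $(1,1)$-form $\omega$ on $V$ is \textbf{slow} if locally $\omega\leq\ddb\psi$ for a psh function $\psi$ with $|\psi|\pb\ell$. A smooth form $\beta$ on $V$ is \textbf{controlled} if locally $|\beta|_\omega\pb\ell$ for some slow $\omega\geq\omega_0$.
\end{defn}

The form $\omega_0$ is slow, with potential $2\sum_{j\leq a}(\operatorname{Re}\zeta_j)^2+\sum_{j>a}|\zeta_j|^2$. Slow forms are closed under sums and under pull-back by maps of pairs. The norm of a differential form decreases when the metric increases. Hence controlled forms make up a bigraded algebra, which is preserved by maps of pairs.

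\begin{lem}\label{lem:slow}
Let $\omega$ be slow.
\begin{enumerate}
\item Locally, $\int_{\ell\leq R}\omega^N\pb R$.
\item If $\omega$ is the pull-back of the Fubini--Study form by a holomorphic map $f\colon V\to\PP^m$, then locally $\omega\leq\exp(C\ell^C)\,\omega_0$.
\end{enumerate}
\end{lem}

\begin{proof}
The set $\{\ell\leq R\}$ is covered by $O(R^a)$ boxes. On each of them, the Chern--Levine--Nirenberg inequality \cite{CLN} bounds the mass of $(\ddb\psi)^N$ by $C\sup|\psi|^N$, with the supremum taken on the doubled box. This proves (1).

For (2), restrict to a disc of fixed radius in an affine line of the coordinates $\zeta$. Let $u$ be the Green potential of $\omega$ on the disc, so that $\ddb u=\omega$ and $u$ vanishes on the boundary. Since $\psi-u$ is subharmonic, the maximum principle gives $-2\sup|\psi|\leq u\leq0$. We can lift $f$ to a holomorphic map $\tilde f$ with values in $\CC^{m+1}$ such that $\log|\tilde f|^2=u$. Cauchy's inequality bounds $\tilde f'(0)$, while $|\tilde f(0)|^{-2}\leq\exp(2\sup|\psi|)$.
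\end{proof}

\subsection{Fibre integrals of controlled forms}
In order to solve $\db$, we enlarge the class of controlled forms.

\begin{defn}\label{def:T}
Let $\cB$ be the sheaf on $\overline V$ of smooth forms $\alpha$ on $V$ which locally satisfy the following two conditions:
\begin{itemize}
\item[(a)] $|\alpha|_{\omega_0}\leq\exp(C\ell^C)$;
\item[(b)] for some $k\geq0$, $\alpha$ is the fibre integral $\int_{\CC^k}\beta$ of a form $\beta$ on $V\times\CC^k$ which is controlled for the pair $(\overline V\times\CC^k,D\times\CC^k)$ and whose support has bounded image in $\CC^k$.
\end{itemize}
Let $\cT\subset\cB$ be the subsheaf of forms $\alpha$ such that $\partial\alpha$, $\db\alpha$ and $\partial\db\alpha$ also lie in $\cB$.
\end{defn}

We can always increase $k$ by wedging with a bump form of integral one, so $\cB$ is closed under sums. It is bigraded, stable under multiplication by log forms, and preserved by maps of pairs. Therefore $\cT$ is a double complex of fine sheaves, which contains $\cE$ and is preserved by maps of pairs.

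\begin{lem}\label{lem:L1}
If $\alpha\in\cB$ and $\omega$ is slow and positive, then locally $\int_{\ell\leq R}|\alpha|_\omega\,\omega^N\pb R$.
\end{lem}

\begin{proof}
Write $\alpha=\int_{\CC^k}\beta$. Using a partition of unity on $\CC^k$, we may assume that $|\beta|_{\omega'}\pb\ell$ for a single slow form $\omega'$. Choose a measurable form $\gamma$ on $V$ with $|\gamma|_\omega\leq C$ and $\alpha\wedge\gamma=|\alpha|_\omega\,\omega^N$. Then $|\beta\wedge\gamma|\leq C\ell^C(\omega+\omega')^{N+k}$. We conclude by Fubini's theorem and Lemma \ref{lem:slow}.(1) on $V\times\CC^k$.
\end{proof}

\begin{thm}[Dolbeault lemma]\label{thm:dolb}
The inclusion $(\cE^{p,\bullet},\db)\subset(\cT^{p,\bullet},\db)$ is a quasi-isomorphism of complexes of sheaves. In particular, $\cT^{p,\bullet}$ is a fine resolution of $\Omega^p_{\overline V}(\log D)$.
\end{thm}

\begin{proof}
We work near a point of $\overline V$, and construct a smoothing homotopy. Let $\rho$ be a cut-off function on $\CC$, equal to $1$ near $0$. Its support is chosen small in terms of the domain of the given forms. Set $c(w)=\rho(w)/\pi w$. Then $\partial c/\partial\bar w=\delta_0-\mu$, where $\mu$ is smooth with compact support.

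Let $*_j$ denote convolution of coefficients in the variable $\zeta_j$, and let $\iota_j$ denote contraction with $\partial/\partial\bar\zeta_j$. Define
\[S_j\alpha=\mu*_j\alpha,\qquad K_j\alpha=c*_j\iota_j\alpha.\]
The operator $S_j$ commutes with $\partial$ and $\db$, and
\begin{equation}\label{eq:homotopy}
\db K_j+K_j\db=\mathrm{id}-S_j,\qquad \partial K_j+K_j\partial=0.
\end{equation}
Both $S_j$ and $K_j$ preserve $\cE$ and condition (a), since $c$ is integrable and $\ell$ has bounded oscillation on boxes.

We show that they preserve $\cB$. The translation $\tau(\zeta,w)=\zeta-we_j$, where $e_j$ is the $j$-th coordinate vector, is a map of pairs. Up to constant factors,
\[S_j\alpha=\int_\CC\tau^*\alpha\wedge\mu\,dw\wedge d\bar w,\qquad K_j\alpha=\int_\CC\tau^*\alpha\wedge c\,dw.\]
Thus $S_j$ preserves (b). For $K_j$ we have to deal with the pole of $c$. Choose $g=C\ell^C$, with $C\geq 1$, such that $|\alpha|_{\omega_0}(\zeta-we_j)\leq e^{g(\zeta)}$ for $w$ in the support of $\rho$. The function $g$ is psh. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and write
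\[c=c'+c'',\qquad c'=\chi(|w|e^{g})\,c.\]
The contribution of $c'$ to $K_j\alpha$ is a smooth form whose $\omega_0$-norm is at most
\[Ce^g\int_{|w|\leq2e^{-g}}\frac{|dw\wedge d\bar w|}{|w|}\leq C.\]
So it is controlled.

For the contribution of $c''$, consider $\psi=\log(1+|w|^2e^{2g})$. This function is psh and satisfies $0\leq\psi\pb\ell$ for bounded $w$. Since $\ddb(\psi^2)\geq2i\,\partial\psi\wedge\db\psi$, the form $\partial\psi$ is controlled. We have
\[\partial\psi=\frac{|w|^2e^{2g}}{1+|w|^2e^{2g}}\Big(\frac{dw}{w}+2\,\partial g\Big).\]
The first factor is at least $1/2$ on the support of $c''$, and $\partial g$ is controlled. Hence $c''dw$ is controlled. If $\alpha=\int_{\CC^k}\beta$, then the contribution of $c''$ is, up to a constant, the integral over $\CC^{k+1}$ of the controlled form $\tau^*\beta\wedge c''dw$. This shows that $K_j\alpha\in\cB$.

By \eqref{eq:homotopy}, $S_j$ and $K_j$ preserve $\cT$. Set $S=S_1\cdots S_N$ and $H=\sum_jS_1\cdots S_{j-1}K_j$, so that
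\[\mathrm{id}-S=\db H+H\db.\]
The operator $S$ is convolution in all variables with a smooth function of compact support. By Lemma \ref{lem:L1} for $\omega_0$, the coefficients of a section of $\cT$ have $L^1$-norm $\pb\ell$ on boxes. Hence $S$ maps $\cT$ into $\cE$.

If $\alpha\in\cT$ is $\db$-closed, then $\alpha=S\alpha+\db H\alpha$ is cohomologous to a log form. If $\alpha\in\cE$ equals $\db\gamma$ with $\gamma\in\cT$, then $\alpha=\db(S\gamma+H\alpha)$ is exact in $\cE$.
\end{proof}

\section{Comparison of the Hodge filtrations}\label{sec:comparison}

\subsection{Smooth spaces}

\begin{thm}\label{thm:smooth}
Let $Y$ be a smooth exponential space, and let $(\overline Y_\B,D)$ be a good compactification of $Y_\B$. Then $\cA(Y_\DR)\subset\Gamma(\overline Y_\B,\cT)$, and this inclusion induces isomorphisms
\[H^q(Y_\DR,\Omega^p)\xrightarrow{\ \simeq\ }H^q(\overline Y_\B,\Omega^p(\log D)).\]
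The spectral sequence \eqref{eq:HdR} of $Y_\DR$ degenerates at $E_1$, and the naive Hodge filtration of $Y_\DR$ is Deligne's Hodge filtration of $Y_\B$.
\end{thm}

\begin{proof}
We may assume that $Y$ is connected, of dimension $N$. Let $\overline Y_\DR\subset\PP^m$ be a good compactification, let $\varphi$ be the Fubini--Study weight on $\cO(1)$, and let $\omega=\ddb\varphi$. By (E2) there is a psh weight $-\varphi+\varphi'+v$, where $v$ is moderate and $\varphi'$ is a standard weight on a line bundle over $Y_\B$. Extend this bundle to $\overline Y_\B$. In a local trivialisation, $\psi=\varphi'+v$ is a moderate function with $\ddb\psi\geq\omega$. Thus $\omega$ is slow for $(\overline Y_\B,D)$.

We claim that
\begin{equation}\label{eq:sandwich}
\cA^{p,q}(Y_\DR)\subset\Gamma(\overline Y_\B,\cT^{p,q})\subset\cD^{p,q}(Y_\DR).
\end{equation}
A tempered form $\alpha$ satisfies $|\alpha|_\omega\pb r\pb\ell$. So it is controlled, and it satisfies condition (a) by Lemma \ref{lem:slow}.(2). Tempered forms are stable under $\partial$ and $\db$, which gives the first inclusion.

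If $\alpha$ is a global section of $\cT$, then Lemma \ref{lem:L1} and the bound $\ell\pb r$ give $\int_{r\leq R}|\alpha|_\omega\,\omega^N\pb R$. Hence $r^{-C}|\alpha|_\omega$ is integrable for some $C$. For $k$ large, Taylor's formula gives $|\gamma|_\omega\leq C'r^{-C}\|\gamma\|_{C^k(\overline Y_\DR)}$ for every test form $\gamma$ with compact support in $Y$. By the Hahn--Banach theorem, $\alpha$ extends to a current on $\overline Y_\DR$. This proves \eqref{eq:sandwich}.

By Theorem \ref{thm:KS}, the composite inclusion in \eqref{eq:sandwich} is a quasi-isomorphism for $\db$. By Theorem \ref{thm:dolb}, the first inclusion therefore induces an injection
\[H^q(Y_\DR,\Omega^p)\hookrightarrow H^q(\overline Y_\B,\Omega^p(\log D)).\]
The spectral sequence \eqref{eq:HdR} converges to $H^*(Y,\CC)$ by Grothendieck's theorem \cite{Gr}. The logarithmic Hodge--de Rham spectral sequence of $\overline Y_\B$ degenerates by Deligne's theorem \cite{De2}. For every $d$ we obtain
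\[b_d(Y)\leq\sum_{p+q=d}\dim H^q(Y_\DR,\Omega^p)\leq\sum_{p+q=d}\dim H^q(\overline Y_\B,\Omega^p(\log D))=b_d(Y).\]
Hence all the injections are bijective, and \eqref{eq:HdR} degenerates.

We have shown that the inclusions
\begin{equation}\label{eq:zigzag}
\cA(Y_\DR)\subset\Gamma(\overline Y_\B,\cT)\supset\Gamma(\overline Y_\B,\cE)
\end{equation}
are filtered quasi-isomorphisms for the filtration by holomorphic degree. All three complexes lie in the smooth de Rham complex of $Y$, so the induced map on $H^*(Y,\CC)$ is the identity. The two outer complexes define the two filtrations in the statement.
\end{proof}

\subsection{Singular cohomology}

\begin{thm}\label{thm:singular}
Let $Y$ be an exponential space. The spectral sequence
\[H^q(Y_\DR,\uO^p)\Longrightarrow H^{p+q}(Y,\CC)\]
degenerates at $E_1$, and the filtration on its abutment is Deligne's Hodge filtration of $Y_\B$.
\end{thm}

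\begin{proof}
Take a hypercovering $Y_\bullet\to Y$ and its compactifications as in Corollary \ref{cor:hyper}. The three complexes in \eqref{eq:zigzag} are preserved by pull-back, so they define cosimplicial filtered complexes. By Theorem \ref{thm:smooth}, the inclusions are filtered quasi-isomorphisms in each cosimplicial degree, and hence on the total complexes.

The left-hand total complex computes the filtered hypercohomology of the Du Bois complex of $Y_\DR$. The right-hand one defines the Hodge filtration of $Y_\B$, and its spectral sequence degenerates at $E_1$ by \cite[\S\S8.1--8.2]{De3}.
\end{proof}

\subsection{Intersection cohomology}

\begin{thm}\label{thm:IH}
Let $Y$ be an exponential space. The spectral sequence
\[H^q(Y_\DR,I\Omega^p)\Longrightarrow IH^{p+q}(Y,\CC)\]
degenerates at $E_1$, and the filtration on its abutment is the Hodge filtration of $IH^*(Y_\B)$.
\end{thm}

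\begin{proof}
The irreducible components of $Y$ are bialgebraic, so we may assume that $Y$ is irreducible of dimension $N$. Let $f\colon\widetilde Y\to Y$ be the functorial resolution, and set $\mathcal K=Rf_*\QQ_{\widetilde Y}[N]$. Let $Q\subset H^*(\widetilde Y)$ be the cohomology of the perverse truncation ${}^{\mathfrak p}\tau_{\leq0}\mathcal K$. The projection of ${}^{\mathfrak p}\mathcal H^0\mathcal K$ onto its summand with full support gives a surjection $Q\to IH^*(Y)$. Both $Q$ and this surjection depend only on the analytic map $f$.

In either algebraic structure, Saito's decomposition theorem \cite{Sa} splits $\mathcal K$, in the derived category of mixed Hodge modules, as the sum of its shifted perverse cohomology objects. It also splits $IC_Y$ off ${}^{\mathfrak p}\mathcal H^0\mathcal K$. On the Betti side, it follows that $F^pIH^*(Y_\B)$ is the image of $Q\cap F^pH^*(\widetilde Y_\B)$.

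The filtered de Rham functor commutes with proper direct images \cite{Sa}. Hence the filtered complex $R\Gamma(Y_\DR,\operatorname{DR}(IC_Y))$ is a direct summand of $R\Gamma(\widetilde Y_\DR,\Omega^\bullet)[N]$. The spectral sequence of the latter degenerates by Corollary \ref{cor:hyper} and Theorem \ref{thm:smooth}, so that of the summand does too. By the same decomposition, the naive filtration on $IH^*(Y)$ is the image of the naive filtration of $\widetilde Y_\DR$ intersected with $Q$. The two filtrations on $H^*(\widetilde Y)$ agree by Theorem \ref{thm:smooth}, and so do their images.
\end{proof}

\section{Growth of the Riemann--Hilbert correspondence}\label{sec:RH}

The aim of this section is the following result.

\begin{thm}\label{thm:Mexp}
For every smooth projective variety $X$ and every reductive group $G$, the bialgebraic space $M(X,G)$ is exponential.
\end{thm}

\begin{proof}
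Choose an embedding $G\subset\Gl_n$. Choose also a smooth projective curve $\Sigma$ of genus at least $2$, with a morphism to $X$ which is surjective on fundamental groups. A complete intersection of high degree in $X\times\PP^2$ will do. We obtain a bialgebraic morphism $M(X,G)\to M(\Sigma,\Gl_n)$.

On the Betti side this morphism is finite, because $G^k/\!/G\to\Gl_n^k/\!/\Gl_n$ is finite for every $k$ \cite{Vi}. Properness and finiteness of fibres can be checked analytically, so it is finite on the de Rham side as well. By Proposition \ref{prop:stable}, it is enough to treat $M(\Sigma,\Gl_n)$.

For this space, (E1) is Proposition \ref{prop:E1}. The Betti space is affine, so its trivial bundle is ample, and (E2) holds for Betti line bundles. For de Rham line bundles, (E2) follows from Proposition \ref{prop:E2}.
\end{proof}

In the rest of the section we write $M=M(\Sigma,\Gl_n)$, and we fix a K\"ahler metric on $\Sigma$.

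\subsection{The Hodge moduli space}
We recall some facts from \cite{Hi}, \cite{Si94} and \cite[\S4]{Si97}. The Hodge moduli space $M_\Hod\to\mathbb A^1$ parametrises semistable bundles of degree zero with a $t$-connection. Its fibres over $0$ and $1$ are $M_\Dol$ and $M_\DR$. It is the good quotient of a framed moduli space $R_\Hod$ by $\Gl_n$. The group $\Gm$ acts on both spaces by rescaling the $t$-connection and leaving the bundle unchanged.

A point of $M_\Dol$ is represented by a solution $(A,\theta)$ of Hitchin's equations, where $A$ is a unitary connection. The map
\begin{equation}\label{eq:twistor}
M_\Dol\times[0,1]\to M_\Hod,\qquad (A,\theta,t)\mapsto(\db_A+t\theta^*,\ t\partial_A+\theta)
\end{equation}
is continuous. For $t>0$ its value is $t\cdot x$, where $x\in M_\DR$ is the flat connection
\begin{equation}\label{eq:flat}
\nabla=d_A+t^{-1}\theta+t\theta^*.
\end{equation}
On the stable locus, \eqref{eq:twistor} is the smooth trivialisation of the twistor family of Hitchin's hyperk\"ahler quotient. In particular, an irreducible flat connection has the form \eqref{eq:flat} for each $t>0$, with $(A,\theta)$ unique up to gauge and smooth in $t$; see also \cite{Mo}. The irreducible connections are dense in $M$.

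\subsection{The size of the monodromy}

\begin{lem}\label{lem:K}
There are a compact set $K\subset M_\Hod$ and a constant $c>0$ with the following property. For every $x\in M$, there is $t\in[c/\ell(x),1]$ such that $t\cdot x\in K$.
\end{lem}

\begin{proof}
Set $\chi_j=\tr\theta^j\in H^0(\Sigma,K_\Sigma^{j})$. Fix Hermitian norms on these finite dimensional spaces, and define
\[\sigma=\Big(\sum_{j=1}^n\|\chi_j\|^{2\,n!/j}\Big)^{1/(2\,n!)}.\]
The function $\sigma$ is proper on $M_\Dol$, because the Hitchin map is proper. It satisfies
\begin{equation}\label{eq:sigma}
\sigma\leq C\|\theta\|_{L^2},\qquad \sup|\theta|\leq C(1+\sigma).
\end{equation}
The first inequality follows from the pointwise bound $|\chi_j|^{2/j}\leq C|\theta|^2$. The second is the usual a priori estimate; see \cite[Lemma 2.7]{Si92} and its proof. Indeed, at a maximum of $|\theta|$ the Bochner formula gives $|[\theta,\theta^*]|\leq C|\theta|$. On the other hand, $|\theta|^2\leq C|[\theta,\theta^*]|+C\sigma^2$ pointwise, since the eigenvalues of $\theta$ are $O(\sigma)$.

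Let $K$ be the image of $\{\sigma\leq1\}\times[0,1]$ under \eqref{eq:twistor}. By density and compactness, it is enough to treat an irreducible $x$. For $t=e^s\leq1$, let $y(s)=(A,\theta)$ be the point of $M_\Dol$ which represents $x$ through \eqref{eq:flat}.

We first bound $\sigma(y(0))$. By Lemma \ref{lem:lift} and \eqref{eq:loj}, $x$ has a monodromy representation in which a fixed set of generators and their inverses have norm at most $e^{C\ell(x)}$. Geodesic interpolation over a triangulation of $\Sigma$ then gives an equivariant map from the universal cover to $\Gl_n/\mathrm U_n$ with Lipschitz constant $C\ell(x)$. The harmonic metric minimises the energy, and its energy is a constant multiple of $\|\theta\|^2_{L^2}$. By \eqref{eq:sigma}, we get $\sigma(y(0))\leq C\ell(x)$.

Now differentiate \eqref{eq:flat} with respect to $s$. Modulo infinitesimal complex gauge transformations of $\nabla$, we get
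\[\dot A+t^{-1}\dot\theta+t\dot\theta^*\equiv t^{-1}\theta-t\theta^*.\]
The exact solution of this equation is
\[v=\Big(\frac{2t}{1+t^2}(\theta-\theta^*),\ \frac{1-t^2}{1+t^2}\,\theta\Big).\]
The tangent space of a hyperk\"ahler quotient is orthogonal to the complex gauge directions, in each of its complex structures. Hence $\dot y$ is the $L^2$-orthogonal projection of $v$ onto this tangent space.

The projection of $(0,\theta)$ generates the scaling of the Higgs field, and the derivative of $\chi_j$ along it is $j\chi_j$. The remainder $v-(0,\theta)$ has $L^2$-norm at most $Ct\|\theta\|_{L^2}$. The differential $d\chi_j(a,\phi)=j\tr(\theta^{j-1}\phi)$ has norm at most $C\sup|\theta|^{j-1}$. As long as $\sigma\geq1$, \eqref{eq:sigma} therefore gives $\|\dot\chi_j-j\chi_j\|\leq Ct\sigma^j$, and so
\[\Big|\frac{d}{ds}\log\sigma(y(s))-1\Big|\leq Ce^s.\]
If $\sigma\geq1$ on $[s,0]$, integration gives $0\leq\log\sigma(y(0))+s+C$. Thus $\sigma(y(s))\leq1$ for some $s\leq 0$ with $e^s\geq c/\ell(x)$.
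\end{proof}

We enlarge $K$ to a compact semialgebraic set, and define
\[\tau(x)=\max\{t\in(0,1]\ :\ t\cdot x\in K\}.\]
By Lemma \ref{lem:lift}, we can choose a compact set $K'\subset R_\Hod$ mapping onto $K$. Fix a smooth Hermitian metric on the universal bundle over $R_\Hod\times\Sigma$.

For a flat bundle $(E,\nabla)$ with a Hermitian metric $h$, let $D_h$ be the Chern connection of $(E,\nabla^{0,1},h)$. We set
\[\Phi_h=\nabla-D_h\in A^{1,0}(\operatorname{End}E).\]
Given $x\in M$, choose a point of $K'$ over $\tau(x)\cdot x$ and rescale it by $\tau(x)^{-1}$. This gives a flat bundle over $x$, equipped with the metric $h_x$ induced by the universal one. By compactness of $K'$,
\begin{equation}\label{eq:test}
\sup|\Phi_{h_x}|\leq C/\tau(x).
\end{equation}

\begin{prop}\label{prop:E1}
On $M$ we have $C^{-1}\ell\leq1/\tau\leq C\ell$. Moreover, $r\pb\ell$ and $\ell\pb r$.
\end{prop}

\begin{proof}
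Lemma \ref{lem:K} gives $1/\tau\leq C\ell$. By \eqref{eq:test} and Gronwall's inequality, the monodromy along a fixed loop has norm at most $e^{C/\tau}$. Traces generate the coordinate ring of $M_\B$, so $\ell\leq C/\tau$.

The function $1/\tau$ is semialgebraic on $M_\DR$ and locally bounded, so $1/\tau\pb r$ by \eqref{eq:loj}. Conversely, the set $\{1/\tau\leq R\}$ is compact. The maximum of $r$ on it is a semialgebraic function of $R$, and hence $r\pb1/\tau$.
\end{proof}

\subsection{The determinant line bundle}
Fix a theta characteristic $K_\Sigma^{1/2}$. Let $\Theta$ be the line bundle on $R_\Hod$ with fibre $\det R\Gamma(\Sigma,E\otimes K_\Sigma^{1/2})^{-1}$. A positive power $\Theta^k$ is the pull-back of an ample line bundle $L$ on $M_\Hod$. Indeed, the polarisation in Simpson's construction \cite{Si94,Si97} is a power of
\[\det H^0(E(m'))^{P(m)}\otimes\det H^0(E(m))^{-P(m')},\qquad m'\gg m\gg0,\]
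where $P$ is the Hilbert polynomial. If $\cO(1)$ is a power of $K_\Sigma$, a comparison of ranks and determinants shows that $P(m)[\cO(m')]-P(m')[\cO(m)]$ is a negative multiple of $[K_\Sigma^{1/2}]$ in the Grothendieck group of $\Sigma$. The action of $\Gm$ does not change $E$, so it lifts to $\Theta$ and to $L$.

A Hermitian metric $h$ on $E$ determines the \textbf{Quillen metric} on $\Theta$, whose weight we denote by $q(h)$. It varies continuously in families and is preserved by isometric isomorphisms. We use the curvature and anomaly formulas \cite{Qu,BGS}, in which $c_1$ and $c_2$ are real constants.
\begin{itemize}
\item[(Q1)] For fixed $h$ and a holomorphic family of operators $\db+a(z)$, we have $\partial_z\partial_{\bar z}\,q=c_1\|a'(z)\|^2_{L^2}$.
\item[(Q2)] For fixed $\db$ and a path of metrics $h_u$, we have $\frac{d}{du}q(h_u)=c_2\int_\Sigma i\tr(h_u^{-1}\dot h_u\,F_{h_u})$.
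\end{itemize}
The curvature of $\Sigma$ does not appear in (Q2), because of the twist by $K_\Sigma^{1/2}$. For a flat bundle, we define the \textbf{energy} of a metric $h$ by $e(h)=\|\Phi_h\|^2_{L^2(h)}$.

\begin{lem}\label{lem:quillen}
There is a constant $C_0$ such that, for any two metrics on any flat bundle of rank $n$,
\[|q(h_1)-q(h_0)|\leq C_0\big(e(h_0)+e(h_1)\big).\]
\end{lem}

\begin{proof}
Join the two metrics by the geodesic $h_u=h_0e^{us}$, and regard $e$ and $q$ as functions of $u\in[0,1]$. All norms are taken with respect to $h_u$. Set $T=\operatorname{ad}s$, $b=D_{h_u}^{1,0}s$ and $P=\nabla^{1,0}s=b-T\Phi$. Then $P$ does not depend on $u$, $\dot\Phi=-b$, and the derivative of the inner product is $\langle T\,\cdot,\cdot\rangle$. Hence
\[e'=-\langle T\Phi,\Phi\rangle-2\operatorname{Re}\langle P,\Phi\rangle,\qquad e''=\|b\|^2+\|P\|^2.\]
Since $s$ is self-adjoint, $\|\db s\|=\|b\|$. Flatness gives $F_{h_u}=-\db\Phi$, and we have $\dot F_{h_u}=\db b$. Integrating by parts in (Q2), we obtain
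\[|q'|\leq C\sqrt{e\,e''},\qquad |q''|\leq Ce''.\]
Let $m=e(0)+e(1)$. By convexity $0\leq e\leq m$, and
\[\int_0^1u(1-u)\,e''\,du=m-2\int_0^1e\,du\leq m.\]
Thus there is $u_0\in[1/3,2/3]$ with $e''(u_0)\leq Cm$, and then $|q'(u_0)|\leq Cm$. Taylor's formula gives
\[|q(1)-q(u_0)|\leq|q'(u_0)|+\int_{u_0}^1(1-u)\,|q''|\,du\leq Cm.\]
The same bound holds for $|q(0)-q(u_0)|$.
\end{proof}

\subsection{A plurisubharmonic weight}
Fix $\kappa\geq\max(C_0,|c_1|)$. On the framed de Rham space $R_\DR\subset R_\Hod$, define a weight on $\Theta^{-1}$ by
\[\psi(\nabla)=\inf_h\big(\kappa\,e(h)-q(h)\big).\]
By Lemma \ref{lem:quillen}, every metric $h$ satisfies
\begin{equation}\label{eq:psi}
|\psi(\nabla)+q(h)|\leq\kappa\,e(h).
\end{equation}
So $\psi$ is locally bounded. It is $\Gl_n$-invariant, and it is upper semicontinuous as an infimum of continuous weights.

The next lemma is a version of Kiselman's minimum principle \cite{Ki} for the gauge group. Its proof uses the factorisation of loops of Hermitian metrics, as in \cite{Do}.

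\begin{lem}\label{lem:psh}
The weight $\psi$ is psh.
\end{lem}

\begin{proof}
A sufficiently small closed holomorphic disc $\Delta$ in $R_\DR$ is given by connections $\nabla_z$ on a fixed smooth bundle which depend holomorphically on $z$. Trivialise $\Theta$ over $\Delta$, and write $J(\nabla,h)=\kappa e(h)-q(h)$.

Given $\varepsilon>0$, there is a smooth loop of metrics $h_z$, for $z\in\partial\Delta$, such that the mean of $J(\nabla_z,h_z)$ exceeds the mean of $\psi$ by at most $\varepsilon$. To see this, choose a continuous function $\psi'>\psi$ on $\partial\Delta$ with nearly the same mean. Then choose a piecewise constant loop with $J<\psi'$, and interpolate between its values on very short arcs.

Fix a metric $h_*$. We apply the factorisation theorem \cite[Theorem 8.1.1]{PS} at each point of $\Sigma$. It gives gauge transformations $g_z$, smooth on $\Delta\times\Sigma$ and holomorphic in the interior of $\Delta$, such that $h_z=g_z^*h_*$ on $\partial\Delta$. They are unique if we require $g_0$ to be positive self-adjoint, so they are globally defined on $\Sigma$. Set
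\[u(z)=J(\nabla_z,g_z^*h_*)=J(g_z\nabla_zg_z^{-1},h_*).\]
Write $g_z\nabla_zg_z^{-1}=d_A+a(z)+b(z)$, where $A$ is a fixed unitary connection, and $a$ and $b$ have types $(0,1)$ and $(1,0)$. Both $a$ and $b$ are holomorphic in $z$, and $\Phi=b+a^*$. By (Q1),
\[\partial_z\partial_{\bar z}\,u=\kappa\big(\|a'\|^2+\|b'\|^2\big)-c_1\|a'\|^2\geq0.\]
Hence $\psi(\nabla_0)\leq u(0)$ is at most the mean of $u$ over $\partial\Delta$. Letting $\varepsilon\to0$, we obtain the sub-mean value inequality for $\psi$.
\end{proof}

\begin{prop}\label{prop:E2}
The inverse of the ample bundle $L$ on $M_\DR$ has a psh weight which differs from a standard weight by $O(\ell^2)$.
\end{prop}

\begin{proof}
We first show that $k\psi$ descends to $M_\DR$. In a local frame of $L$, it is an invariant psh function on a saturated open subset of $R_\DR$. Every point of $R_\DR$ degenerates along a one-parameter subgroup to a point of the closed orbit in its fibre. A subharmonic function on $\CC$ which is constant on $\CC^*$ is constant. Hence $k\psi$ is constant on the fibres of $R_\DR\to M_\DR$.

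By Lemma \ref{lem:lift}, the induced weight on $L^{-1}$ is upper semicontinuous. By the same lemma and curve selection, a germ of holomorphic disc in $M_\DR$ lifts to $R_\DR$ after a ramified cover. So the induced weight is psh.

Let $\varphi$ be a standard weight on $L$ over $M_\Hod$. We apply \eqref{eq:psi} to the metric $h_x$. By \eqref{eq:test} and Proposition \ref{prop:E1}, we have $e(h_x)\leq C\ell(x)^2$. Identify the fibres of $L$ at $x$ and at $\tau(x)\cdot x$ by the action of $\Gm$. Compactness of $K'$ and \eqref{eq:loj} give
\[k\,q(h_x)=\varphi(\tau(x)\cdot x)+O(1)=\varphi(x)+O(\log r(x)).\]
Since $r\pb\ell$, we conclude that $|k\psi+\varphi|\leq C\ell^2$.
\end{proof}

\section{Applications}\label{sec:appl}

Throughout this section, $Y$ is one of the spaces in the Main theorem.

\subsection{Differential forms and vanishing}

\begin{cor}
\begin{enumerate}
\item If $Y$ is smooth, a holomorphic form on $Y$ is algebraic on $Y_\DR$ if and only if it has logarithmic poles on a good compactification of $Y_\B$. In particular, every regular form on $Y_\DR$ is closed.
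\item If $Y$ is finite over $M(X,G)$, then $H^q(Y_\DR,\uO^p)=H^q(Y_\DR,I\Omega^p)=0$ for $p+q>\dim Y$.
\end{enumerate}
\end{cor}

\begin{proof}
The first statement is the case $q=0$ of Theorem \ref{thm:smooth}. In the second, $Y_\B$ is affine, so its cohomology and its intersection cohomology vanish in degrees above $\dim Y$.
\end{proof}

\subsection{Curious hard Lefschetz}
On the Betti side, a symplectic form may degenerate along the boundary of a compactification. On the de Rham side no boundary is involved, and curious hard Lefschetz reduces to linear algebra.

\begin{cor}[Curious hard Lefschetz]\label{cor:CHL}
Suppose that $Y$ is smooth of dimension $2m$, and that $Y_\DR$ carries an algebraic symplectic form $\eta$. Then cup product induces isomorphisms
\[[\eta]^k\colon\Gr_F^{m-k}H^d(Y_\B)\xrightarrow{\ \simeq\ }\Gr_F^{m+k}H^{d+2k}(Y_\B).\]
If $[\eta]$ is proportional to a real class, then $H^*(Y_\B)$ is of Hodge--Tate type.
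\end{cor}

\begin{proof}
Wedging with $\eta^k$ is an isomorphism of vector bundles $\Omega^{m-k}\to\Omega^{m+k}$ on $Y_\DR$. Taking cohomology and applying the Main theorem gives the first statement. These isomorphisms characterise $F$, up to reindexing, as the monodromy filtration of the nilpotent operator $[\eta]$ on $H^*(Y)$. Under the last hypothesis we get $F=\overline F$, which forces all Hodge types to be of the form $(p,p)$.
\end{proof}

The twisted $\Gl_n$-moduli space of a curve $\Sigma$ is smooth, symplectic and finite over $M(\Sigma,\operatorname{PGL}_n\times\Gm)$. In this case Corollary \ref{cor:CHL} recovers Mellit's theorem \cite{Me}, stated for the Hodge filtration, without using a cell decomposition.

\subsection{Galois conjugation}
For $\gamma\in\operatorname{Aut}(\CC)$, the fundamental groups of $X$ and of its conjugate $X^\gamma$ need not be isomorphic \cite{Se}. Their character varieties nevertheless have the same Hodge numbers.

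\begin{cor}
For all $p$ and $d$, we have
\[\dim\Gr_F^pH^d(M_\B(X,G))=\dim\Gr_F^pH^d(M_\B(X^\gamma,G^\gamma)).\]
\end{cor}

\begin{proof}
We have $M_\DR(X^\gamma,G^\gamma)=M_\DR(X,G)^\gamma$, and the formation of $H^q(-,\uO^p)$ commutes with conjugation by $\gamma$.
\end{proof}

\subsection{Perverse numbers}

\begin{exa}[Genus two and rank two]\label{ex:genus2}
Let $M=M(\Sigma,\Sl_2)$ with $\Sigma$ of genus $2$, and let $\widetilde M$ be the blow-up of its singular locus. Felisetti and Mauri determined the mixed Hodge structures on $H^*(M_\B)$, $IH^*(M_\B)$ and $H^*(\widetilde M_\B)$, which are of Hodge--Tate type \cite[\S\S7--8]{FM}. By the Main theorem, their results give Table \ref{table}. Together with their P=W theorem for $\widetilde M$, we obtain
\[\dim H^q(\widetilde M_\DR,\Omega^p)=\dim\Gr^W_{2p}H^{p+q}(\widetilde M_\B)=\dim\Gr^P_pH^{p+q}(\widetilde M_\Dol).\]
So the perverse diamond of \cite[Figure 1]{FM} is the Hodge diamond of the non-proper variety $\widetilde M_\DR$. Its relative hard Lefschetz symmetry corresponds to the isomorphisms $\Omega^{3-k}\simeq\Omega^{3+k}$ given by the symplectic form.
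\end{exa}

\end{document}
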